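\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\SSS}{\mathbf{S}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tc}{\tilde\chi}

\title[Square functions for bilinear Hilbert transforms]{Square functions for families of bilinear Hilbert transforms and applications to rough multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The bilinear analogue of Rubio de Francia's inequality is known for equidistant strips of equal width. We show that it is false for arbitrary strips, and for arbitrary squares, in every range of exponents. We also show that it fails only logarithmically. In the local $L^2$ range, the best constant for $n$ strips has exact order $\sqrt{\log n}$ for smooth cutoffs and is $O(\log n)$ for sharp ones. It follows that all symbols $m(\xi-\eta)$ of bounded $r$-variation are bilinear multipliers in this range if and only if $r<2$. Finally, we show that in dimension at least two the ball is not a bilinear multiplier, including in the local $L^2$ range.
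\end{abstract}

\maketitle

\section{Introduction}

For a bounded measurable function $m$ on $\R$ and Schwartz functions $f,g$, put
\[
B_m(f,g)(x)=\int_{\R^2} m(\xi-\eta)\hat f(\xi)\hat g(\eta)e^{2\pi i x(\xi+\eta)}\,d\xi\, d\eta ,
\]
where $\hat f(\xi)=\int f(x)e^{-2\pi ix\xi}dx$. The symbol $m=\operatorname{sgn}$ gives a multiple of the bilinear Hilbert transform, whose boundedness is the theorem of Lacey and Thiele \cite{LT}. If $m$ is the indicator of an interval $\Omega$ we write $B_\Omega$. This operator restricts the frequencies to a strip, and it is a difference of two modulated bilinear Hilbert transforms.

We always assume $\frac1s=\frac1p+\frac1q$. The \emph{local $L^2$ range} is given by $2<p,q<\infty$ and $s<2$.

Silva \cite{Si}, and then Benea and Muscalu \cite{BM}, proved vector valued inequalities for families of bilinear Hilbert transforms and used them to bound tensor products with paraproducts. There each member of the family acts on its own pair of functions. Here the whole family acts on a single pair, so an estimate has to come from orthogonality between the operators. The linear model is Rubio de Francia's theorem \cite{RdF}: the square function of the Fourier projections to arbitrary disjoint intervals is bounded on $L^p$ for $2\le p<\infty$. Its bilinear analogue would be
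\begin{equation}\label{RF}
\Big\|\Big(\sum_j|B_{\Omega_j}(f,g)|^2\Big)^{1/2}\Big\|_s\le C\|f\|_p\|g\|_q ,
\end{equation}
with $C$ independent of the disjoint intervals $\Omega_j$.

The study of \eqref{RF} began with Lacey \cite{La}, who treated smooth cutoffs to intervals of equal length; see also \cite{BS}. For sharp cutoffs the main result is due to Bernicot \cite{Be}.

\begin{thm}[Bernicot]
In the local $L^2$ range, \eqref{RF} holds for equidistant intervals of equal length.
\end{thm}

To our knowledge the case of arbitrary intervals, discussed in \cite{Be} and \cite{BB}, has remained open. We settle it, and we measure how far \eqref{RF} is from being true.

Fix constants $C_0,C_1,\dots$ and let $\Omega$ be a bounded interval. We call $m$ a \emph{Mikhlin symbol on $\Omega$} if it vanishes outside $\Omega$ and $|m^{(l)}(\tau)|\le C_l\dist(\tau,\partial\Omega)^{-l}$ in the interior, for all $l\ge0$. The indicator of $\Omega$ is an example. We call $m$ a \emph{bump on $\Omega$} if it is smooth on $\R$, vanishes outside $\Omega$, and satisfies $|m^{(l)}|\le C_l|\Omega|^{-l}$. Given $m_1,\dots,m_n$, write
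\[
S(f,g)=\Big(\sum_{j=1}^n|B_{m_j}(f,g)|^2\Big)^{1/2}.
\]

\begin{thm}[Main Theorem]\label{main}
Let $n\ge2$. In parts (a) and (b), let $\Omega_1,\dots,\Omega_n$ be arbitrary disjoint bounded intervals and let $(p,q,s)$ be in the local $L^2$ range.

(a) If each $m_j$ is a Mikhlin symbol on $\Omega_j$, then
\[
\|S(f,g)\|_s\lesssim\log n\,\|f\|_p\|g\|_q .
\]

(b) If each $m_j$ is a bump on $\Omega_j$, then
\[
\|S(f,g)\|_s\lesssim\sqrt{\log n}\,\|f\|_p\|g\|_q .
\]

(c) Let $\Omega_j=\{\tau>0:|\tau^2-4j|\le\frac12\}$ and $1_{\frac12\Omega_j}\le m_j\le1_{\Omega_j}$. For any $1\le p,q<\infty$, the norm of $S$ from $L^p\times L^q$ to $L^s$ is $\gtrsim\sqrt{\log n}$. In particular, \eqref{RF} is false for all these exponents.
\end{thm}

Strips can be replaced by squares with sides parallel to the axes. For arbitrary disjoint squares, Benea and Bernicot \cite{BB} proved an inequality with $\ell^r$ in place of $\ell^2$, for every $r>2$. Bernicot and Vitturi \cite{BV} extended it to sharp cutoffs. The restriction $r>2$ turns out to be necessary. We write $T_\sigma$ for the bilinear multiplier with symbol $\sigma(\xi,\eta)$.

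\begin{thm}\label{squares}
For every large $n$ there is a family of at most $n$ disjoint squares $Q\subset\R^2$ with the following property. If $1_{\frac12Q}\le\sigma_Q\le1_Q$ and $1\le p,q<\infty$, then $(\sum_Q|T_{\sigma_Q}|^2)^{1/2}$ has norm $\gtrsim\sqrt{\log n}$ from $L^p\times L^q$ to $L^s$.
\end{thm}

Logarithmic losses are harmless in applications. Coifman, Rubio de Francia and Semmes \cite{CRS} used the linear inequality to treat multipliers in $V_r$, the space of bounded functions of finite $r$-variation. In the bilinear setting the Lacey--Thiele theorem gives $V_1$. We find the exact threshold.

\begin{thm}\label{variation}
Let $(p,q,s)$ be in the local $L^2$ range and let $1\le r<\infty$.

(a) $B_m$ maps $L^p\times L^q$ into $L^s$ for every $m\in V_r$ if and only if $r<2$.

(b) The inequality $\big(\sum_j\|B_{\Omega_j}(f,g)\|_s^r\big)^{1/r}\lesssim\|f\|_p\|g\|_q$ holds uniformly over all families of disjoint intervals if and only if $r>2$.
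\end{thm}

Our last result also comes from a vector valued inequality in which one input is shared by the whole family. Grafakos and Li \cite{GL} proved that the disc is a bilinear multiplier on $\R$ in the local $L^2$ range. In higher dimensions, Diestel and Grafakos \cite{DG} and Gautam \cite{Ga} proved unboundedness outside that range. We have not found the remaining case in the literature. It follows from a small change in their arguments, which adapt that of Fefferman \cite{Fe2}.

\begin{thm}\label{ball}
Let $d\ge2$ and $1<p,q<\infty$. The indicator of the unit ball of $\R^{2d}$ is not a bilinear multiplier from $L^p(\R^d)\times L^q(\R^d)$ into $L^s(\R^d)$.
\end{thm}

The lower bounds for strips and squares use quadratic phases. These were used by Fefferman \cite{Fe1} against double Fourier series, and by Muscalu, Pipher, Tao and Thiele \cite{MPTT} against the double bilinear Hilbert transform. The linear square function of a chirp is large only near its stationary point, which does no harm in $L^p$. But if $f$ is a chirp, then $t\mapsto f(x+t)f(x-t)$ is stationary at $t=0$ for \emph{every} $x$.

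For the upper bounds we move all the strips to one position. This replaces $g$ by a vector of $n$ modulated copies of $g$, whose $L^2$ norm is too large by a factor $\sqrt n$. The main point, Lemma \ref{sizes}, is that on the trees that matter this vector has size bounded independently of $n$. As a result, $n$ affects only the number of stages in the tree selection. The selection itself is that of \cite{LT} and \cite{MTT}, and the use of exceptional sets follows \cite{MTT} and \cite{Si}. Logarithmic losses for translated, rather than modulated, kernels are studied in \cite{BD}.

Parts (a) and (b) of Theorem \ref{main} are proved in Sections \ref{interp}--\ref{upper}. Section \ref{lower} contains the lower bounds, and Section \ref{appl} proves Theorems \ref{variation} and \ref{ball}.

Some questions are left open. For sharp cutoffs we do not close the gap between $\sqrt{\log n}$ and $\log n$. We do not know whether Theorem \ref{variation}(b) holds with the $\ell^r$ norm inside the $L^s$ norm. We prove no upper bounds outside the local $L^2$ range.

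\section{Notation}

Implicit constants may depend on the exponents and on the constants $C_l$. They never depend on $n$ or on the intervals. We write $e_c(x)=e^{2\pi icx}$, and $M$ is the uncentered Hardy--Littlewood maximal operator. If $f$ takes values in $\ell^2$, then $|f|$ is its pointwise norm and $\lb f,\varphi\rb=\int f\bar\varphi$ is a vector.

For an interval $I$ with center $x_I$, let $\frac12I$ be the concentric interval of half the length, and similarly for squares. Set
\[
\tc_I(x)=\Big(1+\frac{(x-x_I)^2}{|I|^2}\Big)^{-1/2},\qquad
\avg_If=\Big(\frac1{|I|}\int|f|^2\tc_I^{20}\Big)^{1/2}.
\]
Fix a smooth function $\phi$ supported in $[-1,1]$ with $\sum_{l\in\Z}\phi(\cdot-l)=1$.

\section{Interpolation}\label{interp}

We use restricted type interpolation in the following form.

\begin{lemma}\label{rt}
Let $T$ be a bilinear operator taking scalar functions to $\mathbb C^n$-valued functions. Suppose that for each $(p,q,s)$ in the local $L^2$ range and all sets $F,G,H$ of finite positive measure, there is $H'\subset H$ with $|H'|\ge|H|/2$ such that
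\[
\Big|\int T(f,g)\cdot\bar h\Big|\lesssim K|F|^{1/p}|G|^{1/q}|H|^{1-1/s}
\]
whenever $|f|\le1_F$, $|g|\le1_G$ and $|h|\le1_{H'}$. Then $\|T(f,g)\|_s\lesssim K\|f\|_p\|g\|_q$ throughout that range.
\end{lemma}

For $n=1$ this is in \cite[Chapter 3]{Th}. For general $n$, apply the scalar case to $T(f,g)\cdot\overline{e}$, where $e$ is an arbitrary measurable field of unit vectors.

\section{Discretization}\label{disc}

\begin{definition}\label{elem}
Let $A$ be an integer with $100\le|A|\le400$. A family $m_1,\dots,m_n$ is \emph{elementary} if
\[
m_j(\tau)=\sum_{k\in K_j}\beta_{j,k}\big(2^{-k}(\tau-c_j)-A\big),
\]
where the sets $K_j\subset\Z$ are finite, the $\beta_{j,k}$ are supported in $[-1,1]$ with uniformly bounded derivatives of each order, and
\begin{equation}\label{inside}
c_j+A2^k[\tfrac14,2]\subset\Omega_j\qquad(k\in K_j)
\end{equation}
for some disjoint intervals $\Omega_j$. The family is \emph{single scale} if each $K_j$ has at most one element.
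\end{definition}

From now on $L_n=\sqrt{\log n}$ for single scale families, and $L_n=\log n$ otherwise.

\begin{prop}\label{elemthm}
In the local $L^2$ range, an elementary family satisfies $\|S(f,g)\|_s\lesssim L_n\|f\|_p\|g\|_q$.
\end{prop}

We first deduce Theorem \ref{main}(a) and (b) from this. Let $\Theta$ be smooth, equal to $0$ on $(-\infty,101]$ and to $1$ on $[199,\infty)$. Put $\theta(\tau)=\Theta(\tau)-\Theta(\tau/2)$. Write $\Omega_j=(a_j,b_j)$, and define $k_j$ by $1000\le2^{-k_j}|\Omega_j|<2000$. Then
\[
1_{\Omega_j}(\tau)=\sum_{k\le k_j}\theta(2^{-k}(\tau-a_j))+\sum_{k\le k_j}\theta(2^{-k}(b_j-\tau))+\rho_j(\tau),
\]
where $\rho_j$ is a bump on $\Omega_j$ that vanishes within distance $202\cdot2^{k_j}$ of the endpoints. Multiply this identity by $m_j$.

Split $\theta$ into the pieces $\theta\,\phi(\cdot-A)$ with $100\le A\le399$. After truncation to finitely many $k$, the first sum gives $O(1)$ elementary families with $c_j=a_j$. In the same way, the second sum gives $O(1)$ elementary families with $c_j=b_j$ and $A<0$. Split $\rho_j$ using the functions $\phi(2^{-k_j}(\tau-a_j)-i)$. Each of the $O(1)$ relevant integers $i$ gives a single scale family with $A=100$ and $c_j=a_j+(i-100)2^{k_j}$. The truncation is removed by dominated convergence in frequency and Fatou's lemma. This proves (a).

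If the $m_j$ are bumps, they vanish at the endpoints. The terms with $k=k_j-d$ then form $O(1)$ single scale families multiplied by $2^{-d}$. Summing over $d\ge0$ proves (b).

Now fix an elementary family.

\begin{definition}
A \emph{tile} $P$ consists of a dyadic interval $I_P$, of length $2^{-k_P}$, and an integer $l_P$. With $k=k_P$, its frequencies are
\[
\xi_P^1=2^kl_P,\qquad\xi_P^2=\xi_P^1-A2^k,\qquad\xi_P^3=\xi_P^1-\tfrac12A2^k,
\]
and we put $\omega_P^i=\xi_P^i+2^k[-4,4]$. A collection of tiles is \emph{sparse} if the $k_P$ are congruent modulo $20$ and the $l_P$ are congruent modulo $10^4$.

\emph{Wave packets} are Schwartz functions $\varphi_P^i$ with $|\varphi_P^i|\le|I_P|^{-1}\tc_{I_P}^{100}$. The Fourier transform of $\varphi^i_P$ is supported in $\omega_P^i$ for $i=1,2$, and in $\{2\xi:\xi\in\omega_P^3\}$ for $i=3$.
\end{definition}

Given scalar functions $f,g$ and a vector $h=(h_j)$, put $g_j=e_{c_j}g$ and $\vec g=(g_j)$. Define
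\[
u_P=|\lb f,\varphi_P^1\rb|,\qquad
v_P^2=\sum_{j:\,k_P\in K_j}|\lb g_j,\varphi_P^2\rb|^2,\qquad
w_P^2=\sum_{j:\,k_P\in K_j}|\lb h_j,\varphi_P^3\rb|^2,
\]
with $v_P,w_P\ge0$. The model form is
\[
\Lambda_\PP=\sum_{P\in\PP}|I_P|\,u_Pv_Pw_P .
\]

\begin{thm}\label{model}
Let $|F|\le|G|$ and $1\le|H|<2$. Put
\[
E=\{M1_F>20|F|\}\cup\{M1_G>20|G|\}.
\]
If $|f|\le1_F$, $|g|\le1_G$ and $|h|\le1_{H\setminus E}$, then every finite sparse collection $\PP$ satisfies
\[
\Lambda_\PP\lesssim L_n|F|^{1/p}|G|^{1/q}
\]
in the local $L^2$ range.
\end{thm}

Let us check that this implies Proposition \ref{elemthm}. We verify the hypothesis of Lemma \ref{rt}. Elementary families are preserved by dyadic dilations and by reflection, and $B_m(f,g)=B_{m(-\cdot)}(g,f)$. So we may assume $1\le|H|<2$ and $|F|\le|G|$. Since $|E|\le\frac15$, we may take $H'=H\setminus E$.

We have $B_{m_j}(f,g)=e_{-c_j}B_{m_j(\cdot+c_j)}(f,g_j)$, and we absorb the unimodular factor into $h_j$. Insert $1=\sum_l\phi(2^{-k}\xi-l)$ in the term of scale $k$. In the variables $y_1=2^{-k}\xi-l$ and $y_2=2^{-k}\eta-l+A$, the resulting symbol is $\beta_{j,k}(y_1-y_2)\phi(y_1)$. It is supported where $|y_1|\le1$ and $|y_2|\le2$.

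Let $\Phi$ be smooth, equal to $1$ on $[-3,3]$ and supported in $[-4,4]$. A Fourier expansion writes the symbol as
\[
\sum_{\nu\in\Z^2}\gamma_{j,k,\nu}\,e^{2\pi i\nu\cdot y/8}\,\Phi(y_1)\Phi(y_2)\Phi(y_1+y_2),
\qquad|\gamma_{j,k,\nu}|\lesssim(1+|\nu|)^{-300}.
\]
The contribution of one term to $\int B_{m_j}(f,g)\bar h_j$ is the integral of a product of three convolutions, of $f$, $g_j$ and $\bar h_j$. The convolution kernels do not depend on $j$.

Write the integration variable as $x_I+t|I|$, where $I$ is dyadic of length $2^{-k}$ and $|t|\le\frac12$. For fixed $\nu$ and $t$, the three convolutions are then pairings with wave packets, up to a total factor $O((1+|\nu|)^{200})$. Apply Cauchy--Schwarz in $j$ and split the tiles into $O(1)$ sparse collections. Theorem \ref{model} bounds every finite part of the resulting sum. Integrating in $t$ and summing in $\nu$ gives the required estimate.

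\section{Results from time frequency analysis}\label{tf}

All collections of tiles in this section are finite and sparse.

\begin{lemma}[Orthogonality]\label{bessel}
For each index $\iota$, let $\mathcal D_\iota$ be a set of dyadic intervals of one length. Let $\psi_{\iota,I}$, $I\in\mathcal D_\iota$, be Schwartz functions with $|\psi_{\iota,I}|\le|I|^{-1}\tc_I^{100}$ and with Fourier support in a closed set $W_\iota$. Assume that the sets $W_\iota$ are disjoint. Then, for scalar or $\ell^2$-valued $f$,
\[
\sum_{\iota,I}|I|\,|\lb f,\psi_{\iota,I}\rb|^2\lesssim\|f\|_2^2 .
\]
If all the intervals lie in an interval $J$, the right side can be replaced by $|J|(\avg_Jf)^2$.
\end{lemma}

\begin{proof}
The functions $|I|^{1/2}\psi_{\iota,I}$ are orthogonal for different $\iota$. For equal $\iota$ their inner products are $O((1+\dist(I,I')/|I|)^{-2})$. Schur's test gives the first claim, and this argument needs only decay of order $90$.

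For the second claim, note that $\pi=\tc_J^{-10}$ is a polynomial. Multiplication by $\pi$ does not enlarge Fourier supports, and $|\pi\psi_{\iota,I}|\lesssim|I|^{-1}\tc_I^{90}$ because $I\subset J$. Apply the first claim to $f/\pi$ and the functions $\pi\psi_{\iota,I}$.
\end{proof}

\begin{definition}[Trees and sizes]
Let $J$ be a dyadic interval and $\zeta\in\R$. A \emph{tree} $T$ with top $(J,\zeta)$ is a collection of tiles with
\[
I_P\subset J,\qquad|\xi_P^1-\zeta|\le2|A|/|I_P| .
\]
A tile of $T$ is \emph{$i$-central} if $|\xi_P^i-\zeta|<10/|I_P|$. For a collection $\SSS$ and a scalar or $\ell^2$-valued function $f$, put
\[
\size_i(f,\SSS)=\sup_T\Big(\frac1{|J|}\sum_{P\in T}|I_P|\,|\lb f,\varphi_P^i\rb|^2\Big)^{1/2},
\]
where $T\subset\SSS$ runs over trees with no $i$-central tile. Also put
\[
\size_*(\SSS)=\sup_T\Big(\frac1{|J|}\sum_{P\in T}|I_P|\,v_P^2\Big)^{1/2},
\]
where $T\subset\SSS$ runs over trees in which every tile is $1$-central or $3$-central.
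\end{definition}

By sparseness, all tiles of one scale in a tree have the same $l_P$. The three frequencies of a tile are at least $50/|I_P|$ apart, so a tile is central for at most one index. Therefore
\begin{equation}\label{star2}
\size_*(\SSS)\le\size_2(\vec g,\SSS).
\end{equation}
A single tile $P$ is a tree with top $(I_P,\xi_P^i)$, for any $i$. Hence for $P\in\SSS$ we have $|\lb f,\varphi_P^i\rb|\le\size_i(f,\SSS)$ and $v_P\le\size_*(\SSS)$.

The second estimate of the next lemma is the only place where the disjointness of the $\Omega_j$ is used.

\begin{lemma}\label{sizes}
We have
\[
\size_1(f,\SSS)\lesssim\sup_{P\in\SSS}\avg_{I_P}f,\qquad
\size_*(\SSS)\lesssim\sup_{P\in\SSS}\avg_{I_P}g .
\]
\end{lemma}

\begin{proof}
Split a tree according to the maximal intervals among its $I_P$. This reduces matters to trees whose top interval $J$ is one of the $I_P$.

Suppose that no tile is $1$-central. For $k_P=k$, the points of $\omega_P^1$ are at distance between $6\cdot2^k$ and $804\cdot2^k$ from $\zeta$. By sparseness these sets are disjoint for different $k$. Lemma \ref{bessel}, with $\iota=k$, gives the first estimate.

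Now suppose that every tile is $1$-central or $3$-central. We have $\lb g_j,\varphi_P^2\rb=\lb g,e_{-c_j}\varphi_P^2\rb$. With $k=k_P$, the Fourier support of $e_{-c_j}\varphi_P^2$ lies in
\[
\zeta-c_j-2^k[A-14,A+14]\qquad\text{or}\qquad\zeta-c_j-2^k[\tfrac A2-14,\tfrac A2+14],
\]
according as $P$ is $1$-central or $3$-central. Since $|A|\ge100$, both intervals lie in
\[
W_{j,k}=\zeta-\big(c_j+A2^k[\tfrac14,2]\big).
\]
For $k\in K_j$, condition \eqref{inside} gives $W_{j,k}\subset\zeta-\Omega_j$. So these sets are disjoint for different $j$. For fixed $j$ they are disjoint for different $k$, by sparseness. Lemma \ref{bessel}, with $\iota=(j,k)$, gives
\[
\sum_{P\in T}|I_P|v_P^2\lesssim|J|(\avg_Jg)^2 .\qedhere
\]
\end{proof}

On other trees the sets corresponding to $W_{j,k}$ may leave $\zeta-\Omega_j$ and overlap heavily. The next lemma avoids summing $v_P^2$ over such trees.

\begin{lemma}[Single tree estimate]\label{tree}
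If $T\subset\SSS$ is a tree with top $(J,\zeta)$, then
\begin{align}
\sum_{P\in T}|I_P|u_Pv_Pw_P&\le3|J|\size_1(f,\SSS)\size_*(\SSS)\size_3(h,\SSS),\label{tree1}\\
\sum_{P\in T}|I_P|u_P^2v_P^2&\le2|J|\size_1(f,\SSS)^2\size_*(\SSS)^2 .\label{tree2}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{tree1}, split $T$ into the $1$-central tiles, the $3$-central tiles and the rest. On these three parts take the supremum of $u_P$, $w_P$ and $v_P$ respectively, and apply Cauchy--Schwarz to the other two factors. For \eqref{tree2}, take the supremum of $u_P$ on the $1$-central tiles and the supremum of $v_P$ on all other tiles.
\end{proof}

The following lemma is standard \cite{LT,MTT}. We include the proof because our trees differ slightly from the usual ones and our functions are vector valued.

\begin{lemma}[Size Lemma]\label{sizelemma}
Let $f$ be scalar or $\ell^2$-valued, and suppose $\size_i(f,\SSS)\le\sigma$. Then $\SSS$ is the disjoint union of a collection $\SSS'$ with $\size_i(f,\SSS')\le\sigma/2$ and of trees whose top intervals satisfy
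\[
\sum|J|\lesssim\sigma^{-2}\|f\|_2^2 .
\]
\end{lemma}

\begin{proof}
Write $a_P=\lb f,\varphi_P^i\rb$, so that $|a_P|\le\sigma$. Call a tree \emph{upper} if $\xi_P^i-\zeta\ge10/|I_P|$ for all its tiles, and \emph{lower} if $\zeta-\xi_P^i\ge10/|I_P|$ for all its tiles. Call it \emph{heavy} if $\sum_{P\in T}|I_P||a_P|^2\ge\sigma^2|J|/8$.

Select a heavy upper tree with $\zeta$ as large as possible. Remove from $\SSS$ the largest tree with the same top. Repeat until no heavy upper tree remains, and then do the same for lower trees, with $\zeta$ as small as possible. What remains has size at most $\sigma/2$. By symmetry it suffices to bound $\sum|J|$ over the selected upper trees.

Let $P\in T$ and $P'\in T'$ be tiles of selected upper trees, with tops $(J,\zeta)$ and $(J',\zeta')$. We claim that
\begin{equation}\label{strong}
|I_P|<|I_{P'}|\ \text{ and }\ |\xi_P^i-\xi_{P'}^i|\le5/|I_P|\quad\Longrightarrow\quad I_P\cap J'=\emptyset .
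\end{equation}
Indeed, $|\zeta'-\xi_{P'}^i|\le1200/|I_{P'}|\le1/|I_P|$, so $|\zeta'-\xi_P^i|\le6/|I_P|$. It follows that $\zeta'>\zeta$, so $T'$ was selected before $T$. It also follows that $|\xi_P^1-\zeta'|\le2|A|/|I_P|$. If $I_P$ met $J'$, it would lie in $J'$, and $P$ would have been removed together with $T'$. This proves \eqref{strong}.

Let $X=\sum|I_P||a_P|^2$, summed over all tiles of the selected upper trees. Then $\sigma^2\sum|J|\le8X$, and
\[
X^2\le\|f\|_2^2\sum_{P,P'}|I_P||I_{P'}|\,|a_P||a_{P'}|\,|\lb\varphi_P^i,\varphi_{P'}^i\rb| .
\]
Only pairs with $\omega_P^i\cap\omega_{P'}^i\ne\emptyset$ contribute. Pairs of equal scale contribute $O(X)$ to the double sum, by Schur's test.

Fix $P'\in T'$, and consider the contributing $P$ with $|I_P|<|I_{P'}|$. By \eqref{strong} their intervals lie outside $J'$. These intervals are also pairwise disjoint. For two of different lengths this follows again from \eqref{strong}, and for two of the same length it follows from sparseness. Hence the pairs of unequal scale contribute
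\[
\lesssim\sigma^2\sum_{T'}\sum_{P'\in T'}\int_{\R\setminus J'}\tc_{I_{P'}}^{10}\lesssim\sigma^2\sum_{T'}|J'|\lesssim X .
\]
Thus $X\lesssim\|f\|_2^2$.
\end{proof}

\begin{prop}\label{key}
Suppose that $\|f\|_2\le N_1$ and $\|g\|_2\le N_2$. Suppose also that $\avg_{I_P}f\le\alpha_1$ and $\avg_{I_P}g\le\alpha_2$ for all $P\in\SSS$. Put
\[
L=1+\log_+\frac{\sqrt n\,N_2\alpha_1}{N_1\alpha_2}.
\]
Then $\Lambda_\SSS\lesssim L\,\alpha_2N_1\|h\|_2$. For a single scale family, $L$ can be replaced by $\sqrt L$.
\end{prop}

\begin{proof}
Note that $\|\vec g\|_2\le\sqrt nN_2$. Apply Lemma \ref{sizelemma} repeatedly to $f$, $\vec g$ and $h$, with $i=1,2,3$ respectively. Apart from tiles with $u_P=0$, this splits $\SSS$ into collections $\SSS_\mu$, $\mu\in\Z$. Each $\SSS_\mu$ is a union of trees with $\sum|J|\lesssim2^{2\mu}$, and the three sizes on it are at most $2^{-\mu}N_1$, $2^{-\mu}\sqrt nN_2$ and $2^{-\mu}\|h\|_2$.

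By Lemma \ref{sizes} and \eqref{star2},
\[
2^\mu\size_1(f,\SSS_\mu)\size_*(\SSS_\mu)\lesssim t_\mu:=\min(2^\mu\alpha_1,N_1)\,\min(\alpha_2,2^{-\mu}\sqrt nN_2).
\]
We always have $t_\mu\le\alpha_2N_1$. This bound improves geometrically as $2^\mu$ falls below $N_1/\alpha_1$, and as $2^\mu$ rises above $\sqrt nN_2/\alpha_2$. Therefore
\[
\sum_\mu t_\mu\lesssim L\alpha_2N_1,\qquad\sum_\mu t_\mu^2\lesssim L\alpha_2^2N_1^2 .
\]
By \eqref{tree1}, $\Lambda_{\SSS_\mu}\lesssim t_\mu\|h\|_2$. This proves the first claim.

For a single scale family, each $h_j$ is paired with wave packets of one scale only. Lemma \ref{bessel}, with $\iota=l_P$, then gives $\sum_P|I_P|w_P^2\lesssim\|h\|_2^2$. By \eqref{tree2}, $\sum_P|I_P|u_P^2v_P^2\lesssim\sum_\mu t_\mu^2$. Cauchy--Schwarz proves the second claim.
\end{proof}

\section{Proof of the main theorem: the upper bounds}\label{upper}

It remains to prove Theorem \ref{model}. Put
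\[
\alpha_1=\min(1,|F|)^{1/2},\qquad\alpha_2=\min(1,|G|)^{1/2},\qquad D_I=\dist(I,\R\setminus E)/|I| .
\]
The definition of $E$ and the support condition on $h$ give
\begin{equation}\label{avgs}
\begin{gathered}
\avg_If\lesssim(1+D_I)^{1/2}\alpha_1,\qquad
\avg_Ig\lesssim(1+D_I)^{1/2}\alpha_2,\\
\avg_Ih\lesssim(1+D_I)^{-9}.
\end{gathered}
\end{equation}

We first treat the tiles with $D_{I_P}\ge1$. For a fixed interval $I$, Lemma \ref{sizes} gives $v_P\lesssim\avg_Ig$ whenever $I_P=I$. Cauchy--Schwarz and Lemma \ref{bessel}, with $\iota=l_P$, then give
\[
\sum_{P:\,I_P=I}|I|u_Pv_Pw_P\lesssim|I|\avg_If\,\avg_Ig\,\avg_Ih\lesssim|I|D_I^{-8}\alpha_1\alpha_2 .
\]
For $d\ge0$, the dyadic intervals with $2^d\le D_I<2^{d+1}$ lie in $E$. They have bounded overlap, since those containing a point $x$ have length comparable to $2^{-d}\dist(x,\R\setminus E)$. So these tiles contribute
\[
\lesssim\alpha_1\alpha_2\le|F|^{1/p}|G|^{1/q}.
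\]

To the remaining tiles we apply Proposition \ref{key}. We take $N_1=|F|^{1/2}$ and $N_2=|G|^{1/2}$, and we bound the averages by \eqref{avgs}. Since $\|h\|_2\lesssim1$, their contribution is
\[
\lesssim L_nY,\qquad Y=|F|^{1/2}\min(1,|G|)^{1/2}\Big(1+\log\frac{\max(1,|G|)}{\max(1,|F|)}\Big).
\]
Recall that $|F|\le|G|$, that $\frac1p,\frac1q<\frac12$, and that $\frac1p+\frac1q>\frac12$. There are three cases.
\begin{itemize}
\item If $|G|\le1$, then $Y=|F|^{1/2}|G|^{1/2}\le|F|^{1/p}|G|^{1/q}$.
\item If $|F|\le1<|G|$, then $Y=|F|^{1/2}(1+\log|G|)\lesssim|F|^{1/p}|G|^{1/q}$.
\item If $|F|>1$, then $Y\lesssim|F|^{1/2}(|G|/|F|)^{1/q}\le|F|^{1/p}|G|^{1/q}$.
\end{itemize}
This proves Theorem \ref{model}, and with it parts (a) and (b) of Theorem \ref{main}. \qed

\section{Proof of the main theorem: the lower bounds}\label{lower}

For $R\ge1$ let
\[
z=R^{-2}-i,\qquad f_R(x)=e^{-\pi zx^2}.
\]
Then $\hat f_R(\xi)=z^{-1/2}e^{-\pi\xi^2/z}$ and $1/z=(R^{-2}+i)/(1+R^{-4})$. Both $\|f_R^2\|_s$ and $\|f_R\|_p\|f_R\|_q$ are constant multiples of $R^{1/s}$.

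\begin{proof}[Proof of Theorem \ref{main}(c)]
Change variables to $\xi+\eta$ and $\tau=\xi-\eta$, and evaluate the Gaussian integral in $\xi+\eta$. For every bounded $m$ this gives
\begin{equation}\label{chirp}
B_m(f_R,f_R)=(2z)^{-1/2}\lambda_R(m)\,f_R^2,\qquad
\lambda_R(m)=\int m(\tau)e^{-\pi\tau^2/(2z)}\,d\tau .
\end{equation}
If $m$ has compact support, then $\lambda_R(m)$ tends to $\lambda(m)=\int m(\tau)e^{-\pi i\tau^2/2}d\tau$ as $R\to\infty$. Hence the norm of $S$ is $\gtrsim(\sum_j|\lambda(m_j)|^2)^{1/2}$.

On $\Omega_j$ the phase $\pi\tau^2/2$ is within $\pi/4$ of $2\pi j$. Moreover $|\Omega_j|\ge1/(4\sqrt j)$. Therefore
\begin{equation}\label{sqrtj}
\operatorname{Re}\lambda(m_j)\gtrsim j^{-1/2},
\end{equation}
and summing the squares over $j\le n$ gives $\log n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{squares}]
Let $R$ be a large power of $2$. For each $d\in\{1,2,4,\dots,R\}$, take the half open squares of the grid of side $1/(100d)$ that lie in
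\[
\{(\xi,\eta):d<\xi-\eta<2d,\ |\xi|<3R\}.
\]
These squares are disjoint, and there are $O(R^4)$ of them. We have
\[
T_{\sigma_Q}(f_R,f_R)(x)=\frac1z\int\sigma_Q(\xi,\eta)\,e^{-\pi(\xi^2+\eta^2)/z+2\pi ix(\xi+\eta)}\,d\xi\, d\eta .
\]

Fix $x$ with $|x|\le R$, and fix $d$. There are $\gtrsim d^4$ squares of side $1/(100d)$ in our family on which $|\xi-x|\le d$. On such a square $|\eta-x|\le3d$ and $\xi^2+\eta^2\le20R^2$, so the exponential has modulus $\gtrsim1$. The partial derivatives of its argument are
\[
2\pi\Big(x-\frac{\xi}{1+R^{-4}}\Big)\qquad\text{and}\qquad2\pi\Big(x-\frac{\eta}{1+R^{-4}}\Big).
\]
They are at most $4\pi d$ and $8\pi d$ in absolute value. So the argument varies by less than $\pi/4$ on the square, and $|T_{\sigma_Q}(f_R,f_R)(x)|\gtrsim d^{-2}$.

Each $d$ therefore contributes $\gtrsim1$ to $\sum_Q|T_{\sigma_Q}(f_R,f_R)(x)|^2$. The square function is $\gtrsim\sqrt{\log R}$ on $[-R,R]$, so its $L^s$ norm is $\gtrsim\sqrt{\log R}\,\|f_R\|_p\|f_R\|_q$. Take $R$ to be about a small multiple of $n^{1/4}$.
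\end{proof}

\section{Applications to rough multipliers}\label{appl}

We use the norm
\[
\|m\|_{V_r}=\sup|m|+\sup_{\tau_0<\dots<\tau_N}\Big(\sum_i|m(\tau_{i+1})-m(\tau_i)|^r\Big)^{1/r}.
\]
By dominated convergence and Fatou's lemma, Theorem \ref{main}(a) also holds for indicators of unbounded intervals.

\begin{proof}[Proof of Theorem \ref{variation}]
(a) Let $r<2$ and $\|m\|_{V_r}\le1$. We decompose $m$ into step functions as in \cite{CRS}. Let $v(\tau)$ be the $r$-th power of the $r$-variation of $m$ on $(-\infty,\tau]$. Then $v$ is nondecreasing, $0\le v\le1$, and $|m(\tau')-m(\tau)|^r\le v(\tau')-v(\tau)$ for $\tau<\tau'$.

For $k\ge0$, the sets $\{i2^{-k}\le v<(i+1)2^{-k}\}$ partition $\R$ into at most $2^k+1$ intervals. These partitions are nested. Let $m^k$ be constant on each interval of the $k$-th partition, equal to one of the values that $m$ takes there. Then $|m-m^k|\le2^{-k/r}$.

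Put $m^{-1}=0$. The difference $m^k-m^{k-1}$ has at most $2^k+1$ steps, each of height $O(2^{-k/r})$. By Cauchy--Schwarz and Theorem \ref{main}(a),
\[
\|B_{m^k-m^{k-1}}(f,g)\|_s\lesssim(k+1)\,2^{k/2-k/r}\|f\|_p\|g\|_q .
\]
This is summable in $k$ because $r<2$.

Conversely, suppose that every $m\in V_2$ gives a bounded operator. By \eqref{chirp}, $\sup_R|\lambda_R(m)|<\infty$ for each $m\in V_2$. The uniform boundedness principle gives $|\lambda_R(m)|\lesssim\|m\|_{V_2}$, uniformly in $R$. Now take $m=\sum_{j\le n}j^{-1/2}1_{\Omega_j}$, with the intervals of Theorem \ref{main}(c). Then $\|m\|_{V_2}\lesssim\sqrt{\log n}$, while $|\lambda(m)|\gtrsim\log n$ by \eqref{sqrtj}. This is a contradiction for large $n$. Since $V_2\subset V_r$ for $r\ge2$, part (a) follows.

(b) It suffices to treat finite families. Normalize $\|f\|_p=\|g\|_q=1$, and arrange the numbers $\|B_{\Omega_j}(f,g)\|_s$ in decreasing order. Since $s<2$, Minkowski's inequality and Theorem \ref{main}(a) show that the first $n$ of them have $\ell^2$ norm $O(\log(n+1))$. So the $n$-th is $O(n^{-1/2}\log(n+1))$, which is in $\ell^r$ for $r>2$. For $r\le2$ the inequality fails by \eqref{chirp} and \eqref{sqrtj}.
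\end{proof}

\begin{proof}[Proof of Theorem \ref{ball}]
Suppose that the unit ball is a multiplier. By dilation, the operators $T_R$ with symbols $1_{\{|\xi|^2+|\eta|^2<R^2\}}$ are uniformly bounded. For a unit vector $v\in\R^d$, let $\Pi_v$ be the linear multiplier with symbol $1_{\{\eta\cdot v<0\}}$, and write $e_v(x)=e^{2\pi iv\cdot x}$. For Schwartz $f,g$, dominated convergence gives
\[
e_{-Rv}\,T_R(f,e_{Rv}g)\longrightarrow f\,\Pi_vg\qquad(R\to\infty)
\]
at every point.

Keep $f$ fixed, and apply the Marcinkiewicz--Zygmund theorem to the linear operator $g\mapsto T_R(f,g)$. By Fatou's lemma, for any unit vectors $v_j$,
\[
\Big\|f\Big(\sum_j|\Pi_{v_j}g_j|^2\Big)^{1/2}\Big\|_s\lesssim\|f\|_p\Big\|\Big(\sum_j|g_j|^2\Big)^{1/2}\Big\|_q .
\]
Taking the supremum over $f$ with $\|f\|_p=1$, we get
\[
\Big\|\Big(\sum_j|\Pi_{v_j}g_j|^2\Big)^{1/2}\Big\|_q\lesssim\Big\|\Big(\sum_j|g_j|^2\Big)^{1/2}\Big\|_q .
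\]
For $d\ge2$ and $q\ne2$, this inequality is false by Fefferman's construction \cite{Fe2}. So $q=2$, and by symmetry $p=2$.

Now modulate both inputs by $e_{Rv/\sqrt2}$ and let $R\to\infty$. This gives $\|\Pi_v(fg)\|_1\lesssim\|f\|_2\|g\|_2$. When $f$ and $g$ are Gaussians, the Fourier transform of $\Pi_v(fg)$ has a jump across a hyperplane. So $\Pi_v(fg)\notin L^1$, which is a contradiction.
\end{proof}

\end{document}
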